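# Spatio-temporal Regression under an Unknown Conservation Law

Claude

*Autonomous unpublished manuscript*

**Abstract.** The theory of regression under a partial differential equation (PDE) usually requires a known equation with smooth solutions. We remove both requirements for nonlinear transport. The regression function is any bounded entropy solution of a scalar conservation law in $d$ space dimensions, with unknown flux, arbitrary initial and boundary data, and a model error of $L^1$ size $\kappa$. We show that the minimax rate from $n$ noisy point values is, up to a factor $n^{o(1)}$,
$$\max\big\{n^{-1/(D+2)},\ (\kappa^{d+1}/n)^{1/(D+d+3)}\big\},$$
where $D$ is an explicit index of the nonlinearity, equal to $d(d+1)/2$ for Burgers' equation. The lower bound holds for estimators that know the equation. The upper bound is attained by one polynomial-time estimator that knows neither the flux nor $D$ nor $\kappa$.

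## 1 Introduction

Many spatio-temporal data sets record a quantity carried by a flow whose speed depends on the quantity itself. Car density on a road and water saturation in porous rock are standard examples. Both are modeled by conservation laws, and both present the same two difficulties. Solutions develop shocks, and the flux function in the equation is an empirical relation that is rarely known well.

Existing theory for regression under a PDE does not cover this situation. Penalized methods add the residual of a given equation to the least-squares criterion (Arnone et al., 2019; Sangalli, 2021). Li and Yao (2024) instead build the equation into the estimator and obtain minimax rates for linear parabolic equations. They name discontinuities as an obstacle and note that their method needs a correctly specified equation. They leave open the treatment of unknown equations and of nonparametric corrections. Nickl (2024) and Konen and Nickl (2025) treat known nonlinear equations, relying on the smoothing effect of diffusion. Doumèche (2026) finds how the minimax risk over Sobolev balls depends on the model error, for elliptic and hyperbolic equations with known constant coefficients. For conservation laws there is active algorithmic work (Glaubitz et al., 2026; Xiao and Gelb, 2026), but we know of no published minimax theory.

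A nonlinear flux has a regularizing effect of its own. In one dimension it is quantified by the metric entropy bounds of De Lellis and Golse (2005) and Ancona et al. (2019). Combined with the minimum distance method of Yatracos (1985), these would give the $L^1$ rate for a known and exact equation. In several dimensions the standard estimates are isotropic Sobolev bounds (Lions et al., 1994; Tadmor and Tao, 2007), which cannot give the right statistical rate. For the three-dimensional Burgers equation they suggest $n^{-1/22}$, and the best possible Sobolev exponent would suggest $n^{-1/14}$. The true rate is $n^{-1/8}$.

This paper makes two contributions. First, we determine the minimax exponent for every smooth genuinely nonlinear flux, in every dimension and for every size of the model error. Second, we show that this exponent can be attained without knowing the equation, in polynomial time. The estimator averages over thin boxes whose shape depends on the value being estimated, and it learns those shapes from the data. Its analysis combines an oracle inequality, valid for every bounded function, with a geometric description of entropy solutions.

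Section 2 presents the model and the estimator, and Section 3 states the matching bounds. Section 4 gives examples and Section 5 discusses the limits of the results. All proofs are in the Supplementary Material that follows.

## 2 Proposed Methodology

Write $z=(t,x)$ for a point of $\mathcal O=(0,1)^{d+1}$. We consider functions $u:\mathcal O\to[-1,1]$ that obey
$$\partial_tu+\nabla_x\cdot f(u)=g, \tag{1}$$
where $f:[-1,1]\to\mathbb R^d$ is the flux and $g$ is the model error. Put $\Gamma(\xi)=(\xi,f(\xi))$, $a=f'$ and $A=\Gamma'=(1,a)$. We understand (1) in the entropy sense of Kruzhkov (1970): for every $\xi\in[-1,1]$, as distributions in $z$,
$$\operatorname{div}\Gamma(u\vee\xi)\le g1_{\{u>\xi\}},\qquad \operatorname{div}\Gamma(u\wedge\xi)\ge g1_{\{u<\xi\}}. \tag{2}$$
Let $\mathcal U(f,\kappa)$ be the set of all $u$ that satisfy (2) for some $g$ with $\int|g|\le\kappa$. No smoothness, initial condition or boundary condition is imposed. We observe
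$$U_i=u(Z_i)+\varepsilon_i,\qquad i=1,\dots,n. \tag{3}$$

A linear flux only translates the initial data, so that uniformly consistent estimation is impossible. We therefore assume genuine nonlinearity. Let $\mathcal F=\mathcal F(k,D,L)$ be the set of fluxes with the following two properties. The functions $a,a',\dots,a^{(k)}$ are bounded by $L$ and $L$-Lipschitz. For every $c\in[-1,1]$ there are $1\le j_1<\dots<j_d\le k$ with
$$j_1+\dots+j_d\le D,\qquad \big|\det\big(a^{(j_1)}(c),\dots,a^{(j_d)}(c)\big)\big|\ge 1/L. \tag{4}$$
Every smooth flux that satisfies the nondegeneracy condition of Lions et al. (1994) lies in such a class (Silvestre, 2019, Section 2.3).

The value $\xi$ travels in the direction $A(\xi)$. Values within $\delta$ of a level $c$ therefore spread over the set
$$T(c,\delta)=\Big\{\sum_{j=0}^kw_j\,\delta^jA^{(j)}(c)/j!\ :\ \max_j|w_j|<1\Big\},$$
whose volume is at least a constant times $\delta^D$. Call a tube $z+rT(c,\delta)$ *admissible* if it lies in the domain of $u$, $|c|\le1-\delta$, and $|u-c|\le\delta$ almost everywhere on it. Let $\tau_\delta(z)$ be the supremum of the sizes $r$ of admissible tubes centered at $z$, or zero if there are none. The function $\tau_\delta$ is lower semicontinuous.

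**Proposition 1.** *For each $\eta\in(0,1)$ there is a constant $C$ such that, for all $f\in\mathcal F$, $u\in\mathcal U(f,0)$ and $\delta\in(0,1]$,*
$$\int_{\mathcal O}\tau_\delta(z)^{-(1-\eta)}\,dz\le C\delta^{-\eta}.$$

*Remark 1.* Points with no admissible tube of size $r$ thus have volume at most about $r$, as they do near a single planar shock. Since $T(c,\delta)$ contains a ball of radius of order $\delta^k$, the bound also controls Sobolev norms of every order below $1/k$, the exponent conjectured by Lions et al. (1994). That consequence is too weak for our purpose, because the rate is governed by the volume of the tubes and not by their smallest width.

Proposition 1 suggests averaging over tubes, but their shape depends on both $u(z)$ and $f$. We learn the value and the shape together, from coarse to fine.

Let $\theta=1/\log n$ and $\delta_j=\theta^j$, and let $J$ be the first index with $\delta_J\le n^{-1/2}$. Split the sample into $2J$ batches of size $m=\lfloor n/(2J)\rfloor$. Let $\mathcal B$ be the family of all nondegenerate boxes $\{\sum_{l=0}^dw_lb_l:\max_l|w_l|<1\}$ with generators $b_l\in[-1,1]^{d+1}\cap n^{-2}\mathbb Z^{d+1}$. Start from $\hat u_0=0$. For $j=0,\dots,J-1$, put $\lambda=\delta_{j+1}/3$, take two fresh batches, and proceed as follows.

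1. *Group by level.* For $c\in\delta_j\mathbb Z$, let $G_c$ be the set where $\hat u_j$ rounds to $c$.
2. *Smooth.* For $B\in\mathcal B$ and $z\in G_c$, let $h_B(z)$ be the mean of the responses of the first batch in $z+B$, clipped to $[c-3\delta_j,c+3\delta_j]$. Set $h_B(z)=c$ if there are none.
3. *Select.* For each $c$, choose $\hat B$ to minimize
$$\operatorname{score}(B)=\max_{S,\pm}\ \frac1m\sum_{i:\,Z_i\in S}\big[\pm\{h_B(Z_i)-U_i\}-\lambda\big].$$
The sum is over the second batch, and $S$ ranges over the sets $\{z\in G_c:h_{B'}(z)-h_{B''}(z)>2\lambda\}$ with $B',B''\in\mathcal B$. Put $\hat u_{j+1}=h_{\hat B}$ on $G_c$.

The estimator $\hat u$ is $\hat u_J$ clipped to $[-1,1]$. It uses nothing but the data. Since $|\mathcal B|\le(3n^2)^{(d+1)^2}$, it can be fitted and evaluated in time polynomial in $n$ for fixed $d$.

Step 3 is a minimum distance rule in the sense of Yatracos (1985) and Devroye and Lugosi (2001), modified to ignore discrepancies of order $\lambda$. Iterating local averages over data-driven neighborhoods is in the spirit of Polzehl and Spokoiny (2000).

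## 3 Theoretical Guarantees

We make the following assumptions.

- **(A1)** The $Z_i$ are independent, with a common density on $\mathcal O$ that is bounded above and away from zero.
- **(A2)** The $\varepsilon_i$ are independent of each other and of the design, and are centered and sub-Gaussian with a common parameter.

Constants may depend on $d,k,D,L$ and on the constants in these assumptions, but never on $n$, $\kappa$ or $u$. Define
$$\delta_*=\max\big\{n^{-1/(D+2)},\ (\kappa^{d+1}/n)^{1/(D+d+3)}\big\},\qquad q_*=\frac{D+2}{d+1}>1 .$$

**Theorem 1.** *Assume (A1)–(A2). For every $\eta>0$ there is a constant $C$ such that, for all $\kappa\in[0,1]$ and $1\le q\le(1+q_*)/2$,*
$$\sup_{f\in\mathcal F}\ \sup_{u\in\mathcal U(f,\kappa)}\mathbb E\int_{\mathcal O}|\hat u-u|^q\le Cn^\eta\delta_*^q .$$
*If $\kappa=0$, the bound holds for all $1\le q\le q_*$.*

The $L^1$ loss, which is the natural one for conservation laws, is always covered. For $\kappa=0$ the squared loss is covered whenever $D\ge2d$, and hence for every flux when $d\ge3$.

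The next result shows that knowing the equation cannot improve the exponent. Its hypothesis holds whenever $D$ is the smallest value for which $f\in\mathcal F(k,D,L)$ for some $L$.

**Theorem 2.** *Assume (A1)–(A2) with nondegenerate Gaussian noise. Let $f\in\mathcal F$, and suppose that at some level $c_*$ all determinants in (4) with $j_1+\dots+j_d<D$ vanish. For every $q\ge1$ there is a constant $C$ such that, for all $\kappa\in[0,1]$,*
$$\inf_{\tilde u}\sup_{u\in\mathcal U(f,\kappa)}\mathbb E\int_{\mathcal O}|\tilde u-u|^q\ge\delta_*^q/C .$$
*The infimum is over all estimators, including those that use $f$ and $\kappa$.*

Thus the model error is harmless while $\kappa\le n^{-1/(D+2)}$, and it determines the rate beyond that threshold. The lower bound uses only errors with $|g|\le\kappa$ pointwise. The rate is therefore the same if $g$ is measured in any $L^p$ norm.

Theorem 1 rests on an oracle inequality that does not involve the PDE. Say that a box $B$ is *$\delta$-accurate at $z$* if
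$$n|B|\delta^2\ge\theta^{-5},\qquad z+B\subset\mathcal O,\qquad \frac1{|B|}\int_{z+B}|u-u(z)|\le\theta^2\delta .$$
An oracle that chooses the best box for each level fails on a volume
$$F(u,\delta)=\sum_{c\in\delta\mathbb Z}\ \min_{B\in\mathcal B}\big|\{z\in\mathcal O:|u(z)-c|\le3\delta,\ B\text{ is not $\delta$-accurate at }z\}\big| .$$

**Proposition 2.** *Assume (A1)–(A2) and let $\eta>0$. For every measurable $u:\mathcal O\to[-1,1]$ and every $j<J$,*
$$\mathbb E\big|\{|\hat u-u|>6\delta_{j+1}\}\big|\le \frac{Cn^\eta}{\delta_j}\max_{i\le j}\Big\{\delta_iF(u,\delta_i)+\frac1{n\delta_i^2}\Big\}.$$

## 4 Examples

The table lists the two terms of the minimax rate $\delta_*$. The Burgers equation in dimension $d$ has $a(\xi)=(\xi,\xi^2,\dots,\xi^d)$.

| Model | $d$ | $D$ | Exact equation | Model error term | $q_*$ |
|---|---|---|---|---|---|
| Traffic flow, $f''<0$ | 1 | 1 | $n^{-1/3}$ | $(\kappa^2/n)^{1/5}$ | $3/2$ |
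| Two-phase flow, simple inflection in $f$ | 1 | 2 | $n^{-1/4}$ | $(\kappa^2/n)^{1/6}$ | $2$ |
| Burgers | 2 | 3 | $n^{-1/5}$ | $(\kappa^3/n)^{1/8}$ | $5/3$ |
| Burgers | 3 | 6 | $n^{-1/8}$ | $(\kappa^4/n)^{1/12}$ | $2$ |

In each dimension the same estimator attains all of these rates, up to a factor $n^{o(1)}$.

## 5 Discussion

For nonlinear transport, the fact that some conservation law holds is all the prior knowledge needed for the optimal exponent. It replaces a smoothness assumption, and the law itself need not be specified. We do not estimate the flux, which one trajectory need not identify.

Several points remain open. The bounds differ by a factor $n^{o(1)}$. For $\kappa=0$, we do not determine the squared-loss exponent in the two cases $(d,D)=(1,1)$ and $(2,3)$. The running time is a polynomial of high degree, so a practical version would need a local search over boxes, and we report no numerical experiments. Finally, it would be valuable to include a viscosity term and follow the transition to the parabolic theory.

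---

# Supplementary Material: Proofs

## S1 Preliminaries

A *solution* is a function with values in $[-1,1]$ that satisfies (2) with $g=0$. Write $K=(-1,1)^{d+1}$, $\Omega=3K$ and $A_0(\xi)=(1,\xi,\dots,\xi^d)$, and let $e_0,\dots,e_d$ be the coordinate vectors. For a tube $Q$, let $3Q$ be its concentric dilate.

We use three known facts. The last two require $|\{\xi:|\ell\cdot A(\xi)|<s\}|\le Cs^{1/k}$ for unit vectors $\ell$. This holds uniformly on $\mathcal F$ (Silvestre, 2019, Section 2.3).

**(F1) Doubling of variables** (Kruzhkov, 1970; Silvestre, 2019, Section 2.1). Two solutions with the same flux satisfy
$$\operatorname{div}\Gamma(u\vee v\vee\xi)\le0\le\operatorname{div}\Gamma(u\wedge v\wedge\xi).$$
In particular $\mu(u,v)=-\operatorname{div}\Gamma(u\vee v)$ is a nonnegative measure. Put $\nu_u=\int_{-1}^1\mu(u,\xi)\,d\xi$. Testing against cutoffs gives $\nu_u(O)\le C$ for a solution on $O=\mathcal O$ or $O=\Omega$.

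**(F2) Compactness** (Lions et al., 1994; see Silvestre, 2019, for the dependence of the constants). The pairs $(A,u)$ with $f\in\mathcal F$ and $u$ a solution on $\Omega$ form a compact subset of $C^k\times L^1(\Omega)$.

**(F3) De Giorgi estimate** (Silvestre, 2019). There are $C,\gamma_0>0$ such that every solution on $\{|z|<2\}$ satisfies, for all $\xi$,
$$\operatorname*{ess\,sup}_{|z|<1}(u-\xi)_\pm\le C\Big(\int_{|z|<2}(u-\xi)_\pm\Big)^{\gamma_0}.$$

We also need a comparison of shapes. If $|c-c'|\le10\max(\delta,\delta')$, then
$$T(c',\delta')\subset C_0\max(1,\delta'/\delta)^k\,T(c,\delta). \tag{S1}$$
For $\delta=\delta'$, expand $\delta^jA^{(j)}(c')$ about $c$. The remainder is $O(\delta^{k+1})$, and $T(c,\delta)$ contains a ball of radius $\delta^k/C$. The general case follows from $T(c,\delta)\subset T(c,s\delta)\subset s^kT(c,\delta)$ for $s\ge1$.

**Lemma 1.**

*(a) A solution on $\Omega$ with $\nu_u=0$ is continuous on $K$. If also $A=A_0$, then $\tau_\delta\ge1/C$ a.e. on $K$ for all $\delta$.*

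*(b) For each $\beta>0$, solutions on $O=\mathcal O$ or $\Omega$ satisfy $|\{z\in O:\tau_\delta(z)\le r\}|\le C_\beta r$ for all $\delta\in[\beta,1]$ and $r>0$.*

*(c) If $(A_n,u_n)\to(A,u)$ as in (F2), then $\liminf_n\tau_\beta(u_n,z)\ge\tau_{\beta/2}(u,z)/C$ for all $z$, with $C$ independent of $\beta$.*

*Proof.* (a) By continuity in $\xi$, $\operatorname{div}\Gamma(u\vee\xi)=0$ for all $\xi$. One-sided derivatives in $\xi$ show that the sets $\{u>\xi\}$ and $\{u<\xi\}$ are invariant in the direction $A(\xi)$.

Take $\xi_0<\dots<\xi_d$ and $v=\sum_jt_jA(\xi_j)$ with $|t_j|\le1/C$. Moving along these directions one at a time, in decreasing or increasing order of $\xi_j$, gives for a.e. $z\in K$
$$u(z)>\xi_d\Rightarrow u(z+v)>\xi_0,\qquad u(z)<\xi_0\Rightarrow u(z+v)<\xi_d .$$
By Fubini's theorem this holds for a.e. $z$ and a.e. $v$, simultaneously for countably many tuples with linearly independent $A(\xi_j)$. By (4) every interval contains such a tuple, and continuity follows.

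For $A_0$, take levels at mutual distance at least $\delta/(2d+2)$ in $(u(z)-\delta,u(z))$, and likewise in $(u(z),u(z)+\delta)$. If either interval leaves $[-1,1]$, the corresponding bound on $u$ is trivial. Let $c$ be the point of $[-1+\delta,1-\delta]$ nearest to $u(z)$. By the Vandermonde determinant in the variable $(\xi-c)/\delta$, the vectors $v$ fill $T(c,\delta)/C$. Hence $z+T(c,\delta)/C$ is admissible.

(b) There is $\epsilon>0$ such that $\nu_u(\Omega)\le\epsilon$ forces $u$ to oscillate by at most $\beta$ on $\{|z|<\epsilon\}$. Otherwise (F2) gives a sequence of counterexamples converging to a solution with $\nu_u=0$. The limit is continuous by (a), which contradicts (F3).

By scaling, $\tau_\delta(z)\ge\epsilon r/C$ whenever $z+r\Omega\subset O$ and $\nu_u(z+r\Omega)\le\epsilon r^d$. Since $\nu_u(O)\le C$, Fubini's theorem and Markov's inequality show that the remaining points have volume at most $Cr/\epsilon$.

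(c) Let $z+rT(c,\beta/2)$ be admissible for $u$. By (F3), $|u_n-c|\le\beta$ on the tube of half the size for large $n$. Move $c$ to the nearest point of $[-1+\beta,1-\beta]$ and apply (S1). ∎

**Lemma 2.** *Let $u$ be a solution on $O=\mathcal O$ or $\Omega$, let $E\subset O$, and let $N\ge4$ be a fixed constant. For each $\delta$ there are tubes $Q_i=z_i+r_iT(c_i,\delta)$ that cover almost all of $E$, with $z_i\in E$ and dyadic $r_i<\tau_\delta(z_i)/N$. The tubes $3Q_i$ are admissible and have bounded overlap, and $\tau_\delta\asymp r_i$ on $3Q_i$.*

*Proof.* By Lemma 1(b), $\tau_\delta>0$ a.e. For dyadic $r$, let $E_r=\{z\in E:Nr<\tau_\delta(z)\le2Nr\}$. Give each $z\in E_r$ a level $c(z)$ for which the tube of size $Nr$ is admissible, and call $z+(r/2C_0)T(c(z),\delta)$ its core.

Overlapping admissible tubes have levels within $2\delta$, so by (S1) their shapes agree up to the factor $C_0$. Choose a maximal set of points $z_i\in E_r$ with disjoint cores, and put $r_i=r$. The core of any $z\in E_r$ meets one of the chosen cores, so $z\in Q_i$ for some $i$.

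On $3Q_i$ we have $(N-3)r\le\tau_\delta\le(2N+3C_0)r$. The upper bound holds because an admissible tube of size $s$ centered in $3Q_i$ contains one of size $s-3C_0r$ centered at $z_i$. So only boundedly many values of $r$ occur at any point. For a given $r$, the tubes $3Q_i$ through a point have disjoint cores of comparable volume, all inside a fixed dilate of any one of them. Their number is therefore bounded. ∎

## S2 Proof of Proposition 1

We show by compactness that a class of solutions inherits the estimate from a smaller class, provided that most of its rescalings are close to the smaller class. This scheme follows Caffarelli and Peral (1998). Counting bad scales with a monotone quantity follows Cheeger and Naber (2013), and the anisotropic rescaling appears in Silvestre (2019). Here the monotone quantity is the $L^1$ distance between $u$ and its translates in the thinnest direction of the tubes.

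### Rescaling

Suppose first that $k=d$. Let $M_{c,\delta}$ be the matrix with columns $\delta^jA^{(j)}(c)/j!$, $0\le j\le d$, so that $T(c,\delta)=M_{c,\delta}K$. Put $A_{c,\delta}(\zeta)=M_{c,\delta}^{-1}A(c+\delta\zeta)$.

Fix a small $\epsilon_0>0$. Let $\mathcal A$ be the set of curves $A=(1,a)$ with $M_{0,1}=I$ such that, whenever $|c|\le1-\delta$, the matrix $M_{c,\delta}$ is invertible and $A_{c,\delta}^{(d)}$ is $\epsilon_0$-Lipschitz. This set is compact in $C^d$, is invariant under $A\mapsto A_{c,\delta}$, and is contained in a class $\mathcal F(d,d(d+1)/2,L)$. Since $\|M_{c,\delta}^{-1}\|\le C\delta^{-d}$, we have
$$\|A_{c,\delta}-A_0\|_{C^d}\le C\delta. \tag{S2}$$

Let $\mathcal S$ be the compact set of solutions on $\Omega$ with curve in $\mathcal A$, each regarded as a pair $(A,u)$. Let $\mathcal S_0$ be the subset with $A=A_0$. If $Q=z+rT(c,\delta)$ and $3Q$ is admissible, then
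$$u_Q(w)=\{u(z+rM_{c,\delta}w)-c\}/\delta$$
belongs to $\mathcal S$, with curve $A_{c,\delta}$. Tubes are mapped to tubes, so
$$\tau_{\beta\delta}(u,z+rM_{c,\delta}w)\ge r\,\tau_\beta(u_Q,w). \tag{S3}$$

For $A=A_0$ we have $A_{c,\delta}=A_0$. The matrix $M_{c,\delta}$ is then lower triangular, and $M_{c,\delta}e_d=\delta^de_d$ for every level $c$. Moreover,
$$\mu(u_Q,v_Q)(E)=\frac{r|K|}{\delta|Q|}\,\mu(u,v)(z+rM_{c,\delta}E). \tag{S4}$$

### A transfer principle

For $\eta\in(0,1)$ put $p=1-\eta$ and $W(u,\delta)=\int_K\tau_\delta^{-p}$. Each class $\mathcal D\subset\mathcal S$ below carries a weight $\Lambda\ge1$, which equals $1$ unless stated otherwise.

Call $\mathcal D$ *regular* if, for every $\eta$, $W(u,\delta)\le C_\eta\Lambda(u)\delta^{-\eta}$ for all $u\in\mathcal D$ and all $\delta$. Call it *stable* if $u(z+\cdot/10)$ lies in $\mathcal D$, with weight at most $C\Lambda(u)$, for all $u\in\mathcal D$ and $z\in\frac52K$. All classes used below are stable.

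Let $\bar W(\delta)$ be the supremum of $W(u,\delta')/\Lambda(u)$ over $u\in\mathcal D$ and $\delta'\in[\delta,1]$. It is finite by Lemma 1(b). A finite covering and stability give
$$\int_{\frac52K}\tau_{\delta'}^{-p}\le C\Lambda(u)\bar W(\delta)\qquad(\delta'\ge\delta). \tag{S5}$$

Apply Lemma 2 with $O=\Omega$ and $E=K$. Since $\tau_\delta\le3$, we may fix $N$ so large that $3Q_i\subset2K$ and $r_i\le1/12$. Given a function $\Delta:\mathcal S\to[0,\infty]$, let $\Phi=\Phi(r,\delta,\epsilon)$ be the sum of the volumes of those $Q_i$ with $r_i=r$ and $\Delta(u_{Q_i})>\epsilon$.

**Lemma 3.** *Let $\Delta$ be lower semicontinuous with $\{\Delta=0\}$ regular, and let $\mathcal D$ be stable. Suppose that for all $\epsilon$ and $\eta$, every $u\in\mathcal D$ satisfies*
$$\Phi(r,\delta,\epsilon)\le C_{\epsilon,\eta}\Lambda(u)\,\delta^{-\eta}\{r^{1-\eta/2}+r^{1+p}\bar W(\delta)\}. \tag{S6}$$
*Then $\mathcal D$ is regular.*

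*Proof.* Fix $\eta$. There is a constant $C_1$ with the following property: for every $\beta\in(0,1)$ there is $\epsilon>0$ such that
$$\Delta(v)\le\epsilon\ \Longrightarrow\ W(v,\beta)\le C_1\beta^{-\eta}. \tag{S7}$$
Indeed, any sequence with $\Delta(v_n)\to0$ has a subsequence converging to some $v$ with $\Delta(v)=0$. The functions $\tau_\beta(v_n,\cdot)^{-p}$ are uniformly integrable by Lemma 1(b). Lemma 1(c) then gives $\limsup W(v_n,\beta)\le CW(v,\beta/2)\le C'\beta^{-\eta}$, with $C'$ independent of $\beta$. Take $C_1=2C'$.

By (S3),
$$W(u,\beta\delta)\le\sum_i|Q_i|\,r_i^{-p}\,W(u_{Q_i},\beta).$$
We split this sum into three parts, using a threshold $r_0$.

- Tubes with $\Delta(u_{Q_i})\le\epsilon$ contribute at most $C_2\beta^{-\eta}\Lambda\bar W(\delta)$, by (S7), Lemma 2 and (S5). The constant $C_2$ does not depend on $\beta$.
- For every tube, $W(u_{Q_i},\beta)\le C_\beta$ by Lemma 1(b). So tubes with $r_i>r_0$ contribute at most $C_\beta r_0^{-p}$.
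- By (S6), the remaining tubes contribute at most $C_3\Lambda\delta^{-\eta}\{1+r_0\bar W(\delta)\}$, where $C_3$ depends on $\beta$.

Take $r_0=\delta^\eta/C_3$, and fix $\beta$ so small that $C_2\beta^{-\eta}+1\le\beta^{-2\eta}$. Then
$$\bar W(\beta\delta)\le\beta^{-2\eta}\bar W(\delta)+C\delta^{-\eta}.$$
Iteration gives $\bar W(\delta)\le C\delta^{-2\eta}$. Since $\tau_\delta\le3$, this bound with $\eta/2$ in place of $\eta$ proves regularity. ∎

### The Burgers equation

We prove by induction on $d$ that $\mathcal S_0$ is regular. In Steps 1–4 all classes lie in $\mathcal S_0$, and each $\Delta$ is set to $+\infty$ outside $\mathcal S_0$. Write $u^h=u(\cdot+he_d)$.

**Step 1: solutions that dissipate only at levels they do not take.** Let $\varphi(w)=\operatorname{dist}(w,\partial\Omega)$, and put
$$\psi(u,\xi)=\int\varphi\,d\mu(u,\xi)=\int_\Omega\Gamma(u\vee\xi)\cdot\nabla\varphi,\qquad \Delta_1(u)=\int_\Omega\psi(u,u(w))\,dw .$$
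Both functions are bounded and continuous. The class $\mathcal C_1=\{\Delta_1=0\}$ consists of those $u$ with $\mu(u,\xi)=0$ for every $\xi$ in the essential range of $u$. We show that it is regular, using Lemma 3 with $\Delta(u)=\nu_u(\Omega)$. The zero set of this $\Delta$ is regular by Lemma 1(a).

Let $u\in\mathcal C_1$. For $l\in\mathbb Z$, let $\alpha_l\le\alpha_l'$ be the extreme points of its essential range in $[2l\delta,2l\delta+4\delta]$, if there are any. Since $\mu(u,\alpha_l)=\mu(u,\alpha_l')=0$,
$$\int_{\alpha_l}^{\alpha_l'}\mu(u,\xi)\,d\xi=-\operatorname{div}G_l(u),$$
where $G_l(y)$ is the error of the trapezoid rule for $\int_{\alpha_l}^{\alpha_l'}\Gamma(y\vee\xi)\,d\xi$. The integrand is always Lipschitz, and it is smooth unless $\alpha_l<y<\alpha_l'$. Hence
$$|G_l(y)|\le C\delta^3+C\delta^21_{\{\alpha_l<y<\alpha_l'\}} .$$
Test against a cutoff and sum over the $O(1/\delta)$ values of $l$:
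$$\sum_l\int_{\alpha_l}^{\alpha_l'}\mu(u,\xi)(2K)\,d\xi\le C\delta^2 .$$
On each $3Q_i$ the values of $u$ lie in one interval $[\alpha_l,\alpha_l']$, and $\mu(u,\xi)$ vanishes there for $\xi$ outside that interval. Bounded overlap gives $\sum_i\nu_u(3Q_i)\le C\delta^2$. By (S4), $\Delta(u_Q)=r|K|\nu_u(3Q)/(\delta^2|Q|)$. Thus $\Phi\le Cr/\epsilon$, and $\mathcal C_1$ is regular.

**Step 2: solutions of bounded variation in $x_d$.** Let $\Delta(u)=|\partial_du|(\Omega)$ be the total variation in the last coordinate.

If $\Delta(u)=0$ and $d=1$, then $u$ is constant. If $\Delta(u)=0$ and $d\ge2$, then $u=v\circ\pi$, where $\pi$ drops the last coordinate and $v$ solves the Burgers equation in dimension $d-1$. The map $\pi$ sends tubes onto tubes, so $\tau_\delta(u,z)\ge\min\{\tau_\delta(v,\pi z),1/C\}$ on $K$. Hence $\{\Delta=0\}$ is regular by the induction hypothesis.

Let $\mathcal C_2=\{\Delta<\infty\}$, with weight $\Lambda=1+\Delta$. Since
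$$\Delta(u_Q)=r\delta^{d-1}|K|\,|\partial_du|(3Q)/|Q|,$$
we have $\Phi\le Cr\Lambda/\epsilon$. So $\mathcal C_2$ is regular.

**Step 3: solutions that commute with their translates.** Say that two solutions *commute* if $\mu(u,v)=0$. Define
$$\Delta_3(u)=\int_{-6}^6\mu(u,u^h)\big(\Omega\cap(\Omega-he_d)\big)\,dh .$$
This is lower semicontinuous by Fatou's lemma. By continuity of translations, $\mathcal C_3=\{\Delta_3=0\}$ consists of those $u$ that commute with every $u^h$. We show that $\mathcal C_3$ is regular.

*Lattice operations.* If $u$ and $v$ commute, then $u\vee v$ and $u\wedge v$ are weak solutions. By (F1) they are then entropy solutions. For any third solution $v'$, the pointwise equality of the pairs $\{u\vee v,u\wedge v\}$ and $\{u,v\}$ gives
$$\mu(v',u\vee v)+\mu(v',u\wedge v)=\mu(v',u)+\mu(v',v).$$
All four terms are nonnegative. Hence a pairwise commuting family remains so when maxima and minima of its members are added to it.

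*Quantiles.* Let $u\in\mathcal C_3$ and $\Omega'=\frac{11}4K$. The translates $u^h$, $0\le h\le1/4$, commute pairwise on $\Omega'$. Let $V_s(y)$ be the $s$-quantile of $u^h(y)$ when $h$ is uniform on $[0,1/4]$.

For independent uniform $h_1,\dots,h_{N'}$, the order statistics of $u^{h_1},\dots,u^{h_{N'}}$ are built from maxima and minima. They are therefore solutions that commute with all these translates. The expected $L^1(ds)$ distance between the empirical and true quantile functions is at most $N'^{-1/2}$ at each $y$. Passing to a subsequence shows that, for a.e. $s$, $V_s$ is a solution on $\Omega'$ that commutes with every $u^h$, $0\le h\le1/4$.

Shifting $y$ by $he_d$ changes the underlying distribution by at most $4|h|$ in total variation. Hence $\int_0^1|V_s(y+he_d)-V_s(y)|\,ds\le8|h|$, and Fatou's lemma gives $\int_0^1|\partial_dV_s|(\Omega')\,ds\le C$. Cover $\frac94K$ by finitely many small cubes and apply Step 2 with $\eta/2$. For all $\delta'$ and $r'$ this yields
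$$\int_0^1\big|\{y\in\tfrac94K:\tau_{\delta'}(V_s,y)\le r'\}\big|\,ds\le Cr'^{\,1-\eta/2}\delta'^{-\eta/2}. \tag{S8}$$

*Comparison with $\mathcal C_1$.* Fix $\gamma\in(0,1)$, to be chosen below, and put $r'=6C_0\gamma^{-d}r$. Let $\mathcal G$ be the set of pairs $(y,\xi)$ with the following property. Some solution $V$ on $\Omega'$ that commutes with all $u^h$, $0\le h\le1/4$, has an admissible tube $y+r''T(c',\gamma\delta)$ with $r''>r'$ and $|\xi-c'|<2\gamma\delta$. The set $\mathcal G$ is open.

For a.e. $(y,s)$, the inequality $\tau_{\gamma\delta}(V_s,y)>r'$ implies $(y,V_s(y))\in\mathcal G$. Define
$$\mathcal N=\{z\in2K:(z-he_d,u(z))\notin\mathcal G\text{ for all }h\in[0,1/4]\}.$$
For fixed $y$, the functions $h\mapsto u^h(y)$ and $s\mapsto V_s(y)$ have the same distribution. Therefore, by (S8),
$$|\mathcal N|\le\int_{\frac94K}4\int_0^{1/4}1_{\{(y,u^h(y))\notin\mathcal G\}}\,dh\,dy=\int_{\frac94K}\int_0^11_{\{(y,V_s(y))\notin\mathcal G\}}\,ds\,dy\le C_\gamma r^{1-\eta/2}\delta^{-\eta/2}.$$

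Now let $Q$ be one of the $Q_i$, with size $r$ and level $c$. Take $z\in3Q\setminus\mathcal N$ with $|u(z)-c|\le\delta$. There are $h$, $V$ and $c'$ such that $\tilde V=V(\cdot-he_d)$ commutes with $u$, and $|\tilde V-u(z)|\le3\gamma\delta$ on $z+r'T(c',\gamma\delta)$. By (S1) this tube contains $3Q$.

Let $w\in\Omega$ be the point that corresponds to $z$. Since $\operatorname{div}\Gamma(u_Q\vee\tilde V_Q)=0$,
$$\psi(u_Q,u_Q(w))=\int_\Omega\big\{\Gamma(u_Q\vee u_Q(w))-\Gamma(u_Q\vee\tilde V_Q)\big\}\cdot\nabla\varphi\le C\gamma .$$
Integration over $w$ gives $\Delta_1(u_Q)\le C\gamma+C|\mathcal N\cap3Q|/|Q|$. Choose $\gamma$ with $C\gamma\le\epsilon/2$. For $\Delta=\Delta_1$ we then get $\Phi\le C|\mathcal N|/\epsilon$, which is (S6). By Step 1 and Lemma 3, $\mathcal C_3$ is regular.

**Step 4: all of $\mathcal S_0$.** Take $\Delta=\Delta_3$ and $\mathcal D=\mathcal S_0$. Translation of $u_Q$ by $he_d$ corresponds to translation of $u$ by $r\delta^dhe_d$, whatever the level of $Q$. So (S4) and bounded overlap give
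$$\Phi\le\frac{Cr}{\epsilon\delta}\sup_{|h|\le6r\delta^d}\mu(u,u^h)(2K)\le\frac{Cr}{\epsilon\delta}\sup_{|h|\le6r\delta^d}\int_{\frac52K}|u^h-u| .$$
The second inequality comes from testing $\mu(u,u^h)=-\operatorname{div}\{\Gamma(u\vee u^h)-\Gamma(u)\}$ against a cutoff.

Let $\delta'=2^j\delta\le1$. If $\tau_{\delta'}(z)>6r2^{-jd}$, then $z$ and $z+he_d$ lie in one admissible tube, so $|u^h(z)-u(z)|\le2\delta'$ for a.e. such $z$. By (S5) and Markov's inequality,
$$\int_{\frac52K}|u^h-u|\le C\delta+C\sum_{j\ge0:\,2^j\delta\le1}2^j\delta\,(r2^{-jd})^p\,\bar W(\delta)\le C\delta\{1+r^p\delta^{-\eta}\bar W(\delta)\},$$
where we used $1-dp\le\eta$. This proves (S6). Hence $\mathcal S_0$ is regular, and the induction is complete.

### General fluxes

**Step 5: all of $\mathcal S$.** Take $\Delta(A,u)=\|A-A_0\|_{C^d}$, whose zero set is $\mathcal S_0$. By (S2), $\Phi=0$ unless $\delta\ge\epsilon/C$. In that case Lemmas 2 and 1(b) give $\Phi\le C_\epsilon r$. So $\mathcal S$ is regular, in every dimension.

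**Step 6: all of $\mathcal F$.** Let $u\in\mathcal U(f,0)$ and fix a small constant $\beta$. Apply Lemma 2 on $E=O=\mathcal O$ with amplitude $\beta$. By Lemma 1(b), $\sum_i|Q_i|r_i^{-p}\le C$.

Fix $i$. The $(d+1)\times(k+1)$ matrix with columns $A^{(j)}(c_i)/j!$ has full rank, uniformly over $\mathcal F$. Complete it to a square matrix by orthonormal rows orthogonal to the existing ones. Append to $A$ the $k-d$ polynomials that have these rows as Taylor coefficients at $c_i$. This gives a curve $\tilde A$ in $\mathbb R^{k+1}$ with $\pi\tilde A=A$, where $\pi$ is now the projection on the first $d+1$ coordinates.

The Wronskian matrix of $\tilde A$ is uniformly invertible near $c_i$. As in (S2), the rescaled curve $\tilde A_{c_i,\beta}$ lies in the class $\mathcal A$ of dimension $k$, once $\beta$ is small in terms of $d,k,L$. Let $\tilde M$ be the corresponding matrix, and put
$$\tilde u(w)=\{u(z_i+r_i\pi\tilde Mw)-c_i\}/\beta,\qquad w\in(-3,3)^{k+1}.$$
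Then $\tilde u$ belongs to the class $\mathcal S$ of dimension $k$.

The affine map in this formula sends the unit cube onto $Q_i$ and sends tubes onto tubes, so (S3) still holds. The image of Lebesgue measure on $(-2,2)^{k+1}$ has density at least $1/(C|Q_i|)$ on $Q_i$, because each fiber over $Q_i$ contains a unit ball of the kernel. Step 5 and (S5) give
$$\int_{Q_i}\tau_{\beta\delta}^{-p}\le C|Q_i|\,r_i^{-p}\delta^{-\eta}.$$
Summing over $i$ proves Proposition 1 for amplitudes at most $\beta$. Lemma 1(b) covers the larger amplitudes. ∎

## S3 Proof of Proposition 2

We may assume that $n$ is large. Let $P$ be the design distribution, and put
$$E_j=\mathbb E\int(|\hat u_j-u|-\delta_j)_+\,dP,$$
so that $E_0=0$. Since $|\hat u_{j+1}-\hat u_j|\le3.5\,\delta_j$, we have $|\hat u_J-\hat u_j|\le4\delta_j$ and $|\hat u_j|\le4$. In particular
$$\mathbb E\,P(|\hat u-u|>6\delta_j)\le E_j/\delta_j, \tag{S9}$$
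and stage $j$ has at most $C/\delta_j$ nonempty cells $G_c$.

*Selection.* Fix a stage $j$ and condition on the batches used before its Step 3. There are polynomially many choices of $(c,B,S,\pm)$. By Bernstein's inequality, with probability at least $1-n^{-2}$, each empirical average in the score differs from its expectation by at most
$$C\sqrt{P(S)\log n/m}+C\log n/m\ \le\ \tfrac\lambda2P(S)+\omega,\qquad\omega=C\log n/(m\lambda).$$

Fix $c$. Let $B^*$ attain the minimum for this level in $F(u,\delta_j)$, and write $h^*=h_{B^*}$ and $\hat h=h_{\hat B}$. Put
$$b=\int_{G_c}(|h^*-u|-\lambda/2)_+\,dP+\omega .$$
Then $\operatorname{score}(\hat B)\le\operatorname{score}(B^*)\le b$. For $S=\{z\in G_c:\hat h-h^*>2\lambda\}$ it follows that
$$b\ge\int_S(\hat h-u-\tfrac32\lambda)\,dP-\omega\ge\int_S(\hat h-h^*-2\lambda)\,dP-b .$$
The set where $h^*-\hat h>2\lambda$ is treated in the same way, with the other sign. Hence $\int_{G_c}(|\hat h-h^*|-2\lambda)_+\,dP\le4b$. Since $3\lambda=\delta_{j+1}$,
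$$\int_{G_c}(|\hat u_{j+1}-u|-\delta_{j+1})_+\,dP\le5b. \tag{S10}$$

*The oracle box.* Let $z\in G_c$. If $|u(z)-c|>3\delta_j$, then
$$|h^*(z)-u(z)|\le2|u(z)-c|\le4\{|\hat u_j(z)-u(z)|-\delta_j\}.$$
If $|u(z)-c|\le3\delta_j$, then $|h^*(z)-u(z)|\le6\delta_j$ in any case.

Suppose in addition that $B^*$ is $\delta_j$-accurate at $z$. The $P$-mean of $u$ over $z+B^*$ is then within $C\theta^2\delta_j\le\lambda/4$ of $u(z)$. Also $m\ge n\theta/3$, so $mP(z+B^*)\lambda^2\ge(\log n)^2/C$. Bernstein's inequality gives $|h^*(z)-u(z)|\le\lambda/2$ with probability at least $1-n^{-2}$.

Summing (S10) over $c$ and taking expectations, we obtain
$$E_{j+1}\le20E_j+C\delta_jF(u,\delta_j)+\frac{C(\log n)^3}{n\delta_j^2}.$$
Now $J=O(\log n/\log\log n)$, so $20^J=n^{o(1)}$. Iterating this inequality and applying (S9) at index $j+1$ proves the proposition. ∎

## S4 Proof of Theorem 1

Let $u\in\mathcal U(f,\kappa)$, fix a small $\eta>0$, and let $n$ be large. For $\delta\in[\delta_*,1]$ put $r_\delta=(n\delta^{D+2})^{-1/(d+1)}$. We first show that
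$$F(u,\delta)\le Cn^{3\eta}\big\{r_\delta+(r_\delta\kappa/\delta)^{1/2}\big\}. \tag{S11}$$
Let $r=\theta^{-3}r_\delta$. Since $F\le7$, we may assume that $r$ is below a small constant.

*Choice of boxes.* Let $c\in\delta\mathbb Z$, and let $c^\circ$ be the nearest point of $[-1,1]$. By (4), some $d+1$ generators of $rT(c^\circ,\delta)$ span a box of volume at least $r^{d+1}\delta^D/C\ge1/n$. Its inradius is at least $1/(Cn)$. Rounding these generators to $n^{-2}\mathbb Z^{d+1}$ therefore gives $B_c\in\mathcal B$ with
$$B_c\subset2rT(c^\circ,\delta),\qquad n|B_c|\delta^2\ge\theta^{-3(d+1)}/C\ge\theta^{-5}.$$

*Comparison with exact solutions.* Fix $\ell\in(0,1]$ and a constant $N_1$ that is large compared with $\max|a|$. Partition $\mathcal O$ into the maximal dyadic cubes $R$ with side $\ell_R\le\ell$ and $2N_1R\subset\mathcal O$. The dilates $N_1R$ have bounded overlap. The cubes of side $s\le\ell/2$ have total volume at most $Cs$, so
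$$\sum_R|R|\,\ell_R^{-(1-\eta)}\le C\ell^{-(1-\eta)}.$$

For each $R$, choose a Lebesgue time $t_0$ of $t\mapsto u(t,\cdot)$ just before $R$. Let $v$ be the Kruzhkov solution with $g=0$ and data $u(t_0,\cdot)$, extended by zero. Doubling of variables in (2) gives $\operatorname{div}\{\Gamma(u\vee v)-\Gamma(u\wedge v)\}\le2|g|$. Integration over backward cones yields $\int_R|u-v|\le2\ell_R\int_{N_1R}|g|$.

Piece these solutions together into a function $v$ on $\mathcal O$. Let $\delta'=\theta^2\delta/4$, and let $\tau'(z)$ be $\tau_{\delta'}(v,z)$ computed within the cube that contains $z$. By Proposition 1 and scaling,
$$\|u-v\|_{L^1}\le C\kappa\ell,\qquad|\{\tau'\le s\}|\le C(s/\ell)^{1-\eta}\delta'^{-\eta}. \tag{S12}$$

*Accuracy.* Put $s=2C_0(\delta/\delta')^kr$. Let $z$ be a Lebesgue point of $v$ with
$$|u(z)-c|\le3\delta,\qquad|u(z)-v(z)|\le\delta',\qquad\tau'(z)>s.$$
By (S1), $z+B_c$ lies in an admissible tube of $v$ of amplitude $\delta'$. On $z+B_c$ we thus have $|v-u(z)|\le3\delta'$ and $|v-c|\le4\delta$. So $B_c$ is $\delta$-accurate at $z$ unless
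$$\frac1{|B_c|}\int_{z+B_c}|u-v|\,1_{\{|v-c|\le4\delta\}}>\delta'.$$
By Markov's inequality, this last condition holds on a volume of at most $\delta'^{-1}\int|u-v|1_{\{|v-c|\le4\delta\}}$. Each value is within $4\delta$ of at most nine levels $c$. Summing over $c$ and using (S12),
$$F(u,\delta)\le C|\{\tau'\le s\}|+C\|u-v\|_{L^1}/\delta'\le Cn^{2\eta}\big\{(r_\delta/\ell)^{1-\eta}+\kappa\ell/\delta\big\}.$$
Take $\ell=\min\{1,(r_\delta\delta/\kappa)^{1/2}\}$. Since $r_\delta/\ell\ge1/n$, this proves (S11).

*The risk.* Let $\bar q=q_*$ if $\kappa=0$, and $\bar q=(1+q_*)/2$ otherwise. The definition of $\delta_*$ gives
$$r_\delta\le(\delta_*/\delta)^{q_*},\qquad r_\delta\kappa/\delta\le(\delta_*/\delta)^{1+q_*},\qquad(n\delta^3)^{-1}\le r_\delta^{d+1}\le r_\delta .$$
Hence
$$\delta F(u,\delta)+(n\delta^2)^{-1}\le Cn^{3\eta}\,\delta\,(\delta_*/\delta)^{\bar q},$$
and the right side increases as $\delta$ decreases.

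Let $j_*$ be the first index with $\delta_{j_*}\le\delta_*$. Since $\delta_*\ge n^{-1/3}$, we have $j_*\le J$. Proposition 2 gives, for $1\le q\le\bar q$,
$$\mathbb E\int|\hat u-u|^q\le(6\delta_*)^q+\sum_{j<j_*}(6\delta_j)^q\,Cn^{4\eta}(\delta_*/\delta_j)^{\bar q}\le CJn^{4\eta}\delta_*^q .$$
As $\eta$ is arbitrary, the theorem follows. ∎

## S5 Proof of Theorem 2

We use small waves near the level $c_*$, with the scaling of Junca (2014). Let $\delta$ be small, and choose a sign so that $c_*\pm\delta\in[-1,1]$.

Among the vectors $\delta^ja^{(j)}(c_*)$, $1\le j\le k$, choose $d$ with the largest determinant in absolute value. Let $H$ be a large constant times the matrix that they form. By the hypothesis and (4), $|\det H|\asymp\delta^D$ and $\|H\|\le C\delta$. Cramer's rule and Taylor's formula give
$$|H^{-1}\{a(\xi)-a(c_*)\}|\le1\qquad\text{for }|\xi-c_*|\le\delta .$$
In the coordinates $y=H^{-1}\{x-ta(c_*)\}$, all such values therefore travel with speed at most one.

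*Exact solutions.* For $\omega_l\in\{0,1\}$, $l\in7\mathbb Z^d$, solve (1) on $\mathbb R^d$ with $g=0$ and initial data $c_*\pm\delta\sum_l\omega_l1_{\{|y-l|<2\}}$. By the maximum principle and finite speed of propagation, two properties hold for $t<1$. The solution equals $c_*\pm\delta\omega_l$ on the core $\{|y-l|<1\}$. Changing $\omega_l$ alters it only on $\{|y-l|<3\}$, and by at most $\delta$.

At least $\delta^{-D}/C$ cores meet $\mathcal O$ in a volume of at least $\delta^D/C$. Changing one $\omega_l$ gives a Kullback–Leibler divergence of at most $Cn\delta^{D+2}$. Take $\delta=n^{-1/(D+2)}/C_1$ with $C_1$ large. Assouad's lemma (Tsybakov, 2009, Theorem 2.12) then bounds the risk below by $\delta^q/C$. This proves the theorem when $\kappa\le n^{-1/(D+2)}$.

*Inexact solutions.* Suppose that $\kappa>n^{-1/(D+2)}$, so that $\delta_*=(\kappa^{d+1}/n)^{1/(D+d+3)}\le\kappa$. Let $\phi:\mathbb R^{d+1}\to[0,1]$ be smooth, equal to one on the unit ball, and supported in the ball of radius three. Put
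$$u=c_*\pm\delta\sum_{l\in7\mathbb Z^{d+1}}\omega_l\,\phi\big((t,y)/r-l\big).$$
This is a classical solution of (1) with $|g|\le C_2\delta/r$. Take $r=C_2\delta/\kappa$ and $\delta=\delta_*/C_1$. Then $u\in\mathcal U(f,\kappa)$, and $r$ is small when $C_1$ is large.

The cores on which $\phi=1$ have volume of order $r^{d+1}\delta^D$. Those inside $\mathcal O$ fill a fixed fraction of it. Changing one $\omega_l$ gives a divergence of at most $Cn\delta^{D+2}r^{d+1}$, which is small for large $C_1$. Assouad's lemma again gives the lower bound $\delta^q/C$. ∎
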